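\documentclass[11pt]{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fill}{fill}

\title[Counting critical percolation clusters]{Counting critical
  percolation clusters on subdivided triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove the Cardy--Peschel formula for critical site-percolation.
  When every face of a triangulated surface is replaced with a piece
  of the triangular lattice of side $N$, the expected number of
  clusters is the sum of an area term, a perimeter term and an
  explicit multiple of $\log N$ carried by the corners and cone
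  points, up to an error $o(\log N)$. This gives the formula predicted
  by Kov\'acs, Igl\'oi and Cardy for the clusters meeting a polygonal
  contour, including the coefficient $5\sqrt3/(32\pi)$ for a segment.
  For disks, we also identify the next term with the determinant of
  the Laplacian.
\end{abstract}

\maketitle

\section*{Introduction}

The free energy of a planar lattice model in a large domain consists
mostly of a bulk term and a boundary term, both of which depend on the
details of the lattice. At a critical point, the corrections to these
two terms are expected to be \emph{universal}: they should only involve
the shape of the domain and one number attached to the model, its
\emph{central charge}. This is among the oldest predictions of
conformal field theory, and one of the usual ways of measuring the
central charge in practice.

For percolation, the partition function is equal to $1$ and the central
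charge vanishes. The role of the free energy is then played by the
expected number of clusters, and that of the central charge by its
derivative along the family of random-cluster models. The purpose of
this paper is to prove the corresponding predictions for
site-percolation on the triangular lattice, and on the surfaces that
can be built from it.

\subsection{Clusters on a triangulated surface}

Let $T$ be a finite simplicial triangulation of a compact connected
surface, possibly with boundary. We write $F$ for its number of faces,
$B$ for its number of boundary edges, and $d(v)$ for the number of
faces containing a vertex $v$. Let $T_N$ be obtained by cutting each
face into $N^2$ triangles, in the pattern of the triangular lattice.
Color the vertices of $T_N$ black or white, independently and with
probability $1/2$. A \emph{cluster} is a connected component of the set
of vertices of one color. The quantity that we study is
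\[
  k(T_N) := E\big[\text{number of black clusters containing no
    boundary vertex}\big].
\]

Gluing unit equilateral triangles along the pattern of $T$ produces a
surface $M_T$. It is flat with geodesic boundary, except at the
\emph{singular} vertices. These are the interior vertices with
$d(v)\neq6$, which are cone points, and the boundary vertices with
$d(v)\neq3$, which are corners. In both cases the angle is $d(v)\pi/3$.

\subsection{The Cardy--Peschel formula}

Cardy and Peschel \cite{CP} predicted that, for a model of central
charge $c$ on a surface of size $N$, the logarithm of the partition
function contains a term $c\,h\log N$. A corner of angle $\gamma$
contributes $(\pi^2-\gamma^2)/(24\pi\gamma)$ to $h$, and a cone point
of angle $\theta$ contributes $(4\pi^2-\theta^2)/(24\pi\theta)$. In our
setting,
\begin{equation}
  h(T) = \sum_{v \text{ interior}} \frac{36-d(v)^2}{72\,d(v)}
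       + \sum_{v \text{ boundary}} \frac{9-d(v)^2}{72\,d(v)}.
  \label{eq:h}
\end{equation}
For the random-cluster model, differentiating in the cluster weight $Q$
at $Q=1$ turns the logarithm of the partition function into the
expected number of clusters, and $c$ into $c'(1)=5\sqrt3/(4\pi)$; see
\cite{KZ}. In this way Kov\'acs, Igl\'oi and Cardy \cite{KIC} predicted
the logarithmic term in the number of clusters meeting a polygonal
contour, and tested it numerically.

\subsection{Earlier work}

Formulas of this kind are known for the determinant of the discrete
Laplacian; see Kenyon \cite{Kenyon} and, for subdivided surfaces,
Izyurov and Khristoforov \cite{IK}. For percolation, the closest result
that we know of is due to van den Berg and Conijn \cite{BC}, and
concerns the clusters meeting a segment. They obtained the logarithmic
term for a segment on the boundary of a half-plane, which is a
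different problem, with coefficient $\sqrt3/(4\pi)$. For a segment in
the plane, where the predicted coefficient is $5\sqrt3/(32\pi)$, they
proved an upper bound and left the prediction open.

Our starting point is the work of Beffara \cite{Beffara}, who showed
that Cardy's formula holds on $T_N$ for the conformal structure of
$M_T$. His idea is that Smirnov's argument \cite{Smirnov} is local. It
can be tested against any complex coordinate $\Phi$, at the price of
one ``bracket term'' per face, which measures how far the image of that
face under $\Phi$ is from being equilateral. The singular vertices are
invisible in crossing probabilities. We show that they are exactly
what the logarithmic correction counts.

\subsection{Statement of the results}

\begin{theorem}
  \label{thm:CP}
  There exist constants $\alpha$ and $\beta$ such that, for every
  triangulation $T$, as $N\to\infty$,
  \[
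    k(T_N) = \alpha F N^2 + \beta B N
      + \frac{5\sqrt3}{4\pi}\, h(T) \log N + o(\log N).
  \]
\end{theorem}

Let now $\Gamma$ be a union of $|\Gamma|<\infty$ edges of the
triangular lattice. Around each of its vertices, $\Gamma$ cuts the
plane into angular \emph{sectors}; an endpoint carries one sector, of
angle $2\pi$.

\begin{theorem}
  \label{thm:contour}
  For critical site-percolation on the triangular lattice, the expected
  number of black clusters meeting the dilated contour $N\Gamma$ is
  \[
    -2\beta|\Gamma| N + \frac{5\sqrt3}{96\pi}
    \sum_{\gamma} \Big(\frac\gamma\pi-\frac\pi\gamma\Big) \log N
    + o(\log N),
  \]
  where $\gamma$ ranges over the angles of all the sectors. For a
  segment, the coefficient of $\log N$ is $5\sqrt3/(32\pi)$.
\end{theorem}

The term of order $1$ is no longer local. To isolate it, we take linear
combinations in which everything local cancels. A finite family of
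triangulations $T^i$ with real coefficients $\varepsilon_i$ is
\emph{balanced} if $\sum_i \varepsilon_i\, n(T^i)=0$ whenever $n$ is
one of the following: the number of faces, the number of boundary
edges, the number of cone points of a given angle, or the number of
corners of a given angle. Let $\det\Delta_T$ be the zeta-regularized
determinant of the Dirichlet Laplacian of $M_T$.

\begin{theorem}
  \label{thm:det}
  For every balanced family of triangulated disks,
  \[
    \lim_{N\to\infty} \sum_i \varepsilon_i\, k(T^i_N)
    = -\frac{5\sqrt3}{8\pi} \sum_i \varepsilon_i \log\det\Delta_{T^i}.
  \]
\end{theorem}

For instance, if two disks have the same area, the same perimeter and
the same list of singular vertices, then the difference between their
expected numbers of clusters converges, and the limit is given by the
ratio of their determinants.

\subsection{Plan of the article}

Section~\ref{sec:back} gathers the results that we use. In
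section~\ref{sec:limit}, we show that the filled clusters of $T_N$ have
the same intensity in the limit as the filled Brownian loops of $M_T$,
up to a factor $\lambda$. In section~\ref{sec:const} we prove that
$\lambda=5\sqrt3/(8\pi)$, by combining the bracket estimate of
\cite{Beffara} with an orthogonality identity from the recent preprint
\cite{OpenAI}, whose proof we include. The three theorems are derived
in section~\ref{sec:count}, and section~\ref{sec:rem} describes what is
left open. An appendix compares discrete and continuous fillings.

\section{Surfaces, loops and scaling limits}
\label{sec:back}

\subsection{Notation}

We draw $T_N$ on $M_T$ with mesh $1/N$, and see a cluster as the
compact set formed by its vertices and the edges between them. If $T$
has a boundary, let $T^+$ be obtained by attaching a ring of triangles
along each boundary component, so that $M_T$ lies in the interior of
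$M_{T^+}$. The clusters counted by $k(T_N)$ are then the black clusters
of $T^+_N$ contained in the interior of $M_T$.

If $K$ is a compact connected subset of an open topological disk,
$\Fill(K)$ is the union of $K$ and of the relatively compact components
of its complement. If $D$ is a Jordan subdomain, then $K\subset D$ if
and only if $\Fill(K)\subset D$, and the same holds for $\overline D$.

\subsection{Determinants and Brownian loops}

Let $T$ be a triangulated disk. We use the Friedrichs extension of the
Laplacian, and let $\Theta_T(t):=\Tr e^{t\Delta_T}$. As $t\to0$ one has
\cite{BS,Cheeger}
\begin{equation}
  \Theta_T(t) = \frac{\sqrt3\,F}{16\pi t} - \frac{B}{8\sqrt{\pi t}}
    + h(T) + O(e^{-c/t}).
  \label{eq:heat}
\end{equation}
The function
$\zeta_T(s)=\Gamma(s)^{-1}\int_0^\infty t^{s-1}\Theta_T(t)\,dt$ thus
extends meromorphically, with $\zeta_T(0)=h(T)$, and
$\log\det\Delta_T:=-\zeta_T'(0)$. The surface $M_{T_m}$ is the dilation
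of $M_T$ by a factor $m$, so that
\begin{equation}
  \log\det\Delta_{T_m} = \log\det\Delta_T - 2h(T)\log m.
  \label{eq:scale}
\end{equation}

Let $\mu$ be the Brownian loop measure \cite{LW}. It is conformally
invariant, and its restriction to the loops contained in a subdomain is
the loop measure of that subdomain. On $M_T$, the loops with duration
in $dt$ have mass $\Theta_T(t)\,dt/t$ (see \cite{APPS} for the
resulting interpretation of determinants). Almost every loop contained
in a closed polygon is contained in its interior.

A planar Brownian loop of duration $t$ and generator $\Delta/2$ has a
filling of expected area $\pi t/5$ \cite{GT}, and such loops have
intensity $dt/(2\pi t^2)$ per unit area. By scaling, in the plane,
\begin{equation}
  \mu\big\{\ell : 0\in\Fill(\ell),\ 1\leqslant\diam\ell<2\big\}
  = \frac1{2\pi}\cdot\frac\pi5\cdot2\log2 = \frac{\log 2}5.
  \label{eq:fifth}
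\end{equation}

\subsection{Percolation in the plane}

Let $U$ be a bounded Jordan domain with smooth boundary, and restrict
to $U$ critical percolation on the triangular lattice of mesh $\delta$.
Let $\mathcal C^\delta_U$ be the collection of its black clusters. Let
$\omega^\delta_U$ be the collection of the topological rectangles in
$U$ that are crossed by a black path, with the topology of \cite{SS}.
Convergence of collections of clusters means that those of diameter
larger than any given constant can be matched with limiting ones, at a
Hausdorff distance tending to $0$.

\begin{theorem}
  \label{thm:flat}
  The following statements hold.
  \begin{enumerate}
  \item \textup{(Smirnov \cite{Smirnov}, Camia--Newman \cite{CN},
      Camia--Conijn--Kiss \cite{CCK}; see also \cite{GPS,HS}.)} As
    $\delta\to0$, the pair $(\omega^\delta_U,\mathcal C^\delta_U)$
    converges in law. The limit $(\omega_U,\mathcal C_U)$ is
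    conformally invariant, and $\mathcal C_U$ is a.s.\ a measurable
    function of $\omega_U$.
  \item \textup{(Schramm--Smirnov \cite{SS}.)} If $U$ is cut into
    finitely many pieces by finitely many paths of finite length, with
    finitely many double points, then $\omega_U$ is a.s.\ a measurable
    function of its restrictions to the open pieces.
  \item \textup{(Werner \cite{Werner}.)} There is
    $\lambda\in(0,\infty)$, independent of $U$, such that the fillings
    of the elements of $\mathcal C_U$ disjoint from $\partial U$ have
    as intensity measure $\lambda$ times the image under filling of the
    Brownian loop measure of $U$.
  \end{enumerate}
\end{theorem}

Besides the Russo--Seymour--Welsh (RSW) estimates and the FKG and BK
inequalities, we use three arm exponents from \cite{SW}. They are $5/4$
for four alternating arms, $35/12$ for six arms that are not all of the
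same color, and $2$ for three arms in a half-plane.

\section{The scaling limit of the clusters}
\label{sec:limit}

\subsection{A priori estimates}

In the next lemma, distances are graph distances, and only the clusters
avoiding the boundary are considered.

\begin{lemma}
  \label{lem:rsw}
  For every $T$ there is $C<\infty$ such that the following holds on
  $T_N$, for all $N$ and all $1\leqslant r\leqslant R$. The probability
  that a given ball of radius $R$ meets at least $n$ clusters of
  diameter at least $R$ is at most $Ce^{-n/C}$. The probability that a
  given ball of radius $r$ meets such a cluster is at most
  $C(r/R)^{1/C}$. The same holds on the triangular lattice.
\end{lemma}

\begin{proof}
  We work in $T^+_N$ if $T$ has a boundary. Consider an annulus of
  ratio $2$ which is either flat or centered at a cone point, and which
  surrounds no other singular vertex. It contains a circuit of a given
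  color with probability bounded below, because such a circuit can be
  assembled from crossings of a bounded number of flat rectangles; this
  is the argument of \cite{Beffara}. A ball of radius $r$ is separated
  from distance $R/2$ by at least $c\log(R/r)-C$ disjoint annuli of
  this kind, which gives the second bound. For the first one, cover the
  ball with a bounded number of smaller ones, each surrounded by such
  an annulus of diameter less than $R$. Distinct clusters cross these
  annuli disjointly, so the BK inequality applies.
\end{proof}

\subsection{Identification of the limit}

We need to know that the limit is conformally invariant for whole
clusters, including those that wind around cone points. As in
\cite{Beffara}, we work in one flat region at a time. Part~(2) of
Theorem~\ref{thm:flat} allows us to put the regions together.

\begin{proposition}
  \label{prop:limit}
  Let $T$ be a triangulated disk, and let $\varphi$ be a conformal map
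  from the interior $S$ of $M_T$ onto the unit disk $\mathbb D$. Let
  $A\subset S$ be compact and $\varepsilon>0$. Let $\psi$ be a function
  on compact connected subsets of $S$, continuous for the Hausdorff
  distance, such that $\psi(K)=0$ unless $K\subset A$ and
  $\diam K\geqslant\varepsilon$. Then, summing over the black clusters
  of $T_N$,
  \[
    E\sum_K\psi(K) \longrightarrow
    E\sum_{K\in\mathcal C_{\mathbb D}}\psi(\varphi^{-1}(K)).
  \]
\end{proposition}

\begin{proof}
  We compare two models on $S$. One is percolation on $T_N$, and the
  other is the preimage under $\varphi$ of percolation with mesh $1/N$
  in $\mathbb D$. The statement holds for the second one by
  Theorem~\ref{thm:flat} and Lemma~\ref{lem:rsw}. By the same lemma the
  sums are uniformly integrable, so it is enough to couple the models
  in such a way that the two sums are close with high probability.

  Call a cluster \emph{relevant} if $\psi$ does not vanish on it. Fix a
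  small $\eta>0$. In both models, with probability tending to $1$ as
  $\eta\to0$, uniformly in large $N$, no relevant cluster comes within
  $2\eta$ of a singular vertex. We assume this from now on. Let $G$ be
  the set of points at distance at most $\eta$ from $A$ and at least
  $\eta$ from the singular vertices. Choose
  $\rho<\min(\varepsilon,\eta)/10$ and finitely many flat round disks
  $U_j$ of radius $\rho$, centered in $G$, such that the concentric
  disks $U'_j$ of radius $\rho/2$ cover $G$.

  \emph{Step 1: coupling the local clusters.} The circles
  $\partial U_j$ cut $\bigcup U_j$ into finitely many cells. In either
  model, the crossing configurations of the open cells are independent
  in the limit. Each of them has the same limiting law in both models,
  by conformal invariance. By parts (1) and (2) of
  Theorem~\ref{thm:flat}, the limit of the black clusters of the
  restriction to $U_j$ is a measurable function of the configurations
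  in the cells of $U_j$. By conformal invariance again, this function
  is the same in both models. The local clusters of all the $U_j$
  therefore have the same \emph{joint} limit in both models. Hence, for
  any $s>0$ and for large $N$, there is a coupling in which the
  following holds with probability close to $1$: for each $j$, every
  black cluster of $U_j$ of diameter at least $\rho/4$ in one model has
  a partner in the other model, at Hausdorff distance less than $s$.

  Let $\Sigma$ be a finite union of smooth curves, avoiding the
  singular vertices, that meets every continuum of diameter at least
  $\rho/3$ lying within distance $\rho/2$ of $G$. If two distinct black
  clusters of diameter at least $\rho/4$ come within $10s$ of a point
  of $\Sigma$, they create four alternating arms there. The probability
  that this happens somewhere on $\Sigma$ is at most
  $s^{-1}s^{5/4+o(1)}$ as $s\to0$. We may thus assume that it happens
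  in neither model.

  \emph{Step 2: every connected black set $X\subset G$ of diameter at
    least $3\rho$, in one model, lies in the $s$-neighborhood of a
    single black cluster of the other model.} If $x\in X\cap U'_j$ is a
  vertex, its cluster in $U_j$ extends to the boundary of $U_j$, so it
  has a partner. Let $K(x,j)$ be the cluster containing this partner.
  Suppose that $x'\in X\cap U'_l$ is equal or adjacent to $x$. There is
  a path in $X$ from $x$, of diameter at least $\rho/3$, which stays
  within distance $2\rho/5$ of $x$. It belongs to both local clusters
  and it meets $\Sigma$. So $K(x,j)$ and $K(x',l)$ come within $s$ of
  the same point of $\Sigma$, and they are equal. The claim follows
  because $X$ is connected.

  \emph{Step 3: matching the clusters.} Let $K$ be a relevant cluster
  in one model, and let $K'$ be the cluster given by Step 2. Pick
  $x\in K\cap\Sigma$ and $x'\in K'$ within distance $s$ of $x$. Suppose
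  that $K'$ has a vertex at distance more than $2s$ from $K$. Follow a
  path in $K'$ from $x'$ up to the first such vertex $y$, and add to it
  a path in $K'$ from $x'$ of diameter between $3\rho$ and $4\rho$. The
  union is contained in $G$, so by Step 2 it lies within $s$ of one
  cluster of the first model. That cluster comes within $2s$ of $x$,
  hence it is $K$, which contradicts the choice of $y$.

  So $K$ and $K'$ are at Hausdorff distance at most $3s$. Our
  assumption on $\Sigma$ shows that each of them is the only cluster of
  its model that is this close to the other. The relevant clusters of
  both models are thus matched in a one-to-one way. Since $\psi$ is
  uniformly continuous and the number of relevant clusters is tight,
  letting $N\to\infty$, then $s\to0$ and then $\eta\to0$ concludes the
  proof.
\end{proof}

By part (3) of Theorem~\ref{thm:flat} and the conformal invariance of
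$\mu$, the limiting intensity of the filled black clusters of $T_N$ is
$\lambda$ times that of the filled Brownian loops of $M_T$.

\section{The value of the constant}
\label{sec:const}

\subsection{Framework of the proof}

In this section we work on the triangular lattice of mesh $1$, and
identify a face with its center. A finite cluster $K$ \emph{encloses} a
face $a$ if every chain of adjacent faces from $a$ to infinity contains
a face with a vertex in $K$. Let $\nu(R)$ be the expected number of
black clusters of diameter less than $R$ that enclose a given face. We
compute its growth in two ways, first exactly on the lattice and then
from the scaling limit, and obtain the following.

\begin{proposition}
  \label{prop:lambda}
  The constant of Theorem~\ref{thm:flat} is $\lambda=5\sqrt3/(8\pi)$.
\end{proposition}

\subsection{Orthogonality}

Consider percolation on a finite triangulation of the oriented sphere.
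The edges of the trivalent dual graph that separate the two colors form
a uniformly random even subgraph, which is a union of disjoint
\emph{loops}. For a loop $L$, remove $L$ and its vertices from the dual
graph, seen as a topological space. A \emph{piece} is a pair $(L,C)$
where $C$ is a connected component of what remains; $C$ may be a single
open edge.

Number the three dual edges at each face $t$ by $j=0,1,2$ in
counterclockwise order, and let $\tau=e^{2\pi i/3}$. Set
$Z_t(L,C)=\tau^j$ if $t$ is on $L$ and the dual edge at $t$ not used by
$L$ has number $j$ and lies in $C$. Set $Z_t(L,C)=0$ otherwise. For a
function $X$ of the pieces, write $\|X\|^2:=E\sum_{(L,C)}|X(L,C)|^2$.

The next lemma and the idea of its proof come from
\cite[Section~2]{OpenAI}. It is a second-moment form of Smirnov's
color-switching lemma, in the language of \cite{KS}.

\begin{lemma}
  \label{lem:orth}
  For all complex numbers $(p_t)$, one has
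  $\|\sum_t p_tZ_t\|^2=\frac34\sum_t|p_t|^2$.
\end{lemma}

\begin{proof}
  A face is on a loop with probability $3/4$, and exactly one piece
  then has $Z_t\neq0$. This gives the diagonal terms.

  Let $t\neq u$. Then
  $E\sum Z_t\overline{Z_u}=\sum_{j,l}\tau^{j-l}P[A_{jl}]$, where
  $A_{jl}$ is the event that $t$ and $u$ are on the same loop $L$, and
  that their unused edges have numbers $j$ and $l$ and lie in the same
  component $C$. Let $P'$ be the uniform measure on the subgraphs whose
  vertices of odd degree are exactly $t$ and $u$. There are as many of
  these as there are even subgraphs.

  For each possible $L$, fix a path from $t$ to $u$ in $C$. Taking the
  symmetric difference with this path is a bijection from the even
  subgraphs containing $L$ to the subgraphs containing $L$ that are odd
  exactly at $t$ and $u$. In the latter, $t$ and $u$ are joined by
  three disjoint paths, and the one outside $L$ goes from edge $j$ to
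  edge $l$. Conversely, three such paths determine $L$. So $P[A_{jl}]$
  is the $P'$-probability that $t$ and $u$ are joined by three disjoint
  paths, one of which matches $j$ with $l$.

  On the sphere, such a matching reverses the cyclic order: it is
  $l=m-j$ modulo $3$ for some $m$. Its total contribution is
  $\sum_j\tau^{2j-m}=0$.
\end{proof}

\subsection{Controlling the bracket term}

Let $R$ be a large integer, and let $a$ and $b$ be two faces that
differ by a translation of length $R$. Take a lattice hexagon of side
$10R$ around $a$, and close it into a sphere with one more vertex,
joined to its whole boundary. Set
\[
  \Phi(z) := \chi(z)\log\frac{z-a}{z-b},
\]
where $\chi$ is a smooth cut-off equal to $1$ for $|z-a|\leqslant2R$
and to $0$ for $|z-a|\geqslant3R$, with $|\nabla\chi|=O(1/R)$. In the
region where $\chi$ varies, we use the branch of the logarithm that
vanishes at infinity. The form $d\Phi$ is then single-valued and closed
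away from $a$ and $b$, and we extend it by $0$ to the added faces.

For a face $t$, let $\xi_j(t)$ be the integral of $d\Phi$ along the
side crossed by its $j$-th dual edge, oriented counterclockwise. If
$t\neq a,b$, these three numbers add up to $0$, so that
\[
  \xi_j(t) = p_t\tau^j+q_t\bar\tau^j, \qquad
  3q_t=\xi_0(t)+\tau\xi_1(t)+\tau^2\xi_2(t).
\]
Here $3q_t$ is the bracket term of \cite{Beffara}, and we estimate it
as is done there. If $t$ is at distance $r\leqslant R/2$ from
$\{a,b\}$, a Taylor expansion gives $q_t=O(r^{-2})$ and
$|p_t|=r^{-1}+O(r^{-2})+O(R^{-1})$. On the $O(R^2)$ other faces, $p_t$
and $q_t$ are $O(1/R)$. There are $4/\sqrt3$ faces per unit area, hence
\begin{equation}
  \sum_{t\neq a,b}|p_t|^2=\frac{16\pi}{\sqrt3}\log R+O(1), \qquad
  \sum_{t\neq a,b}|q_t|^2=O(1).
  \label{eq:pq}
\end{equation}

For a piece $(L,C)$, let $V(L,C)$ be the sum of $\xi_j(t)$ over the
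pairs $(t,j)$ such that $Z_t(L,C)=\tau^j$. The corresponding sides form
the boundary, oriented clockwise, of the union of the faces whose
centers lie in $C$. (If $C$ is a single open edge, there are two
opposite sides and they cancel.) Therefore
\[
  V(L,C) = 2\pi i\,\big(\mathbf 1_{b\in C}-\mathbf 1_{a\in C}\big).
\]
On the other hand,
$V=\sum_{t\neq a,b}(p_tZ_t+q_t\overline{Z_t})$ up to the contributions
of the faces $a$ and $b$, which have bounded norm. By
Lemma~\ref{lem:orth} and \eqref{eq:pq},
$\|V\|=(4\sqrt3\,\pi\log R)^{1/2}+O(1)$. Dividing $\|V\|^2$ by $4\pi^2$
gives
\begin{equation}
  E\,\#\{(L,C): C\text{ contains exactly one of }a,b\}
  =\frac{\sqrt3}\pi\log R+O\big(\sqrt{\log R}\big).
  \label{eq:sep}
\end{equation}

\subsection{Concluding the proof}

At most two loops pass through $a$ or $b$, and they contribute $O(1)$
to \eqref{eq:sep}. Any other loop contributes $2$ if it separates $a$
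from $b$ in the dual graph, and $0$ otherwise. A separating loop meets
a straight chain of faces from $a$ to $b$. So, by the RSW and BK
estimates used for Lemma~\ref{lem:rsw}, those of diameter at least
$R/4$ contribute $O(1)$.

A smaller loop is the outer boundary of a cluster, black or white. It
separates $a$ from $b$ exactly when that cluster encloses one of them.
Counting the two pieces, the two points and the two colors, the
left-hand side of \eqref{eq:sep} is $8\nu(R/4)+O(1)$. Hence
\begin{equation}
  \nu(R)=\frac{\sqrt3}{8\pi}\log R+O\big(\sqrt{\log R}\big).
  \label{eq:nu}
\end{equation}

Now rescale by $1/R$ around $a$, and apply Theorem~\ref{thm:flat} in a
disk of radius $4$. By Lemma~\ref{lem:fill} in the appendix, a cluster
encloses $a$ in the limit if and only if its filling contains $0$. By
Lemma~\ref{lem:rsw}, the number of clusters of diameter between $R$ and
$2R$ enclosing $a$ is uniformly integrable. Together with
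\eqref{eq:fifth}, this shows that
\[
  \nu(2R)-\nu(R)\longrightarrow\frac{\lambda\log2}5.
\]
Summing over dyadic values of $R$ and comparing with \eqref{eq:nu}
gives $\lambda/5=\sqrt3/(8\pi)$, which is
Proposition~\ref{prop:lambda}. \qed

\section{Counting the clusters}
\label{sec:count}

\subsection{Removing the small clusters}

For a vertex, edge or face $\sigma$ of $T$, let $D^\sigma$ be its
\emph{star}, \emph{i.e.} the union of the faces containing it. This is
a triangulated disk. It is a wheel for an interior vertex, a fan for a
boundary vertex, a rhombus for an interior edge, and a triangle
otherwise.

Let $K$ be a compact connected subset of the interior of $M_T$. Call
$K$ \emph{small} if it is contained in the interior of some $D^\sigma$,
and \emph{large} otherwise. The diameters of large sets are bounded
below. If $K$ is small, the vertices whose open stars contain $K$ span
a simplex, and $K$ lies in the interior of $D^\sigma$ exactly when
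$\sigma$ is a nonempty face of this simplex. Hence
\begin{equation}
  \sum_\sigma(-1)^{\dim\sigma}\,
  \mathbf 1\{K\subset\operatorname{int}D^\sigma\}
  =\mathbf 1\{K\text{ is small}\}.
  \label{eq:ie}
\end{equation}
Whether a set of vertices is a black cluster depends only on its colors
and on those of its neighbors. Summing \eqref{eq:ie} over clusters
therefore gives the exact identity
\begin{equation}
  k(T_N)=\sum_\sigma(-1)^{\dim\sigma}k(D^\sigma_N)+b_N(T),
  \label{eq:stars}
\end{equation}
where $b_N(T)$ is the expected number of large black clusters. By
Lemma~\ref{lem:rsw}, $b_N(T)=O(1)$.

\subsection{The determinant}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
  Let $T$ be a disk, and apply Proposition~\ref{prop:limit} to $T^+$.
  Being a large subset of the interior of $M_T$ is a property of
  $\Fill(K)$. Its indicator function can be discontinuous only at sets
  that are contained in $M_T$, or in some $D^\sigma$, and touch its
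  boundary. These sets are negligible for $\mu$, hence for the limiting
  intensity. So $b_N(T)$ converges to $\lambda$ times the $\mu$-mass of
  the large loops. Applying \eqref{eq:ie} to the loops of each given
  duration, we get
  \begin{equation}
    b_N(T)\longrightarrow\lambda\int_0^\infty
    \Big(\Theta_T(t)-\sum_\sigma(-1)^{\dim\sigma}\Theta_{D^\sigma}(t)\Big)
    \frac{dt}t.
    \label{eq:big}
  \end{equation}

  A triangulation has $(3F-B)/2$ interior edges and $B$ boundary
  vertices, and $\sum_vd(v)=3F$. So the number of its stars of each
  type is a linear function of $F$, of $B$ and of the numbers of
  singular vertices of each type. In a balanced family, the stars thus
  cancel both in \eqref{eq:stars} and in \eqref{eq:big}, and
  \[
    \sum_i\varepsilon_i\,k(T^i_N)\longrightarrow
    \lambda\int_0^\infty\sum_i\varepsilon_i\Theta_{T^i}(t)\,\frac{dt}t.
  \]
  By \eqref{eq:heat}, the sum $\sum_i\varepsilon_i\Theta_{T^i}(t)$ is
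  exponentially small as $t\to0$. Its Mellin transform is therefore
  entire. Since $1/\Gamma(s)=s+O(s^2)$, the last integral is
  $\sum_i\varepsilon_i\zeta'_{T^i}(0)$. We conclude with
  Proposition~\ref{prop:lambda}.
\end{proof}

\subsection{The area and perimeter terms}

\begin{lemma}
  \label{lem:poly}
  There exist $\alpha$ and $\beta$ such that, for every $T$, the
  remainder
  \[
    r_T(N):=k(T_N)-\alpha FN^2-\beta BN
  \]
  satisfies $|r_T(N')-r_T(N)|\leqslant C(T)$ whenever
  $N\leqslant N'\leqslant2N$.
\end{lemma}

\begin{proof}
  For $R\geqslant1$, let $k_R(T_N)$ be the contribution to $k(T_N)$ of
  the clusters whose diameter for the graph distance is at most $R$.
  Sharing each cluster equally among its vertices writes $k_R(T_N)$ as
  a sum over the vertices $x$ of $T_N$. The term of $x$ depends only on
  the ball of radius $2R+1$ around $x$.

  Choose $A=A(T)$ large, and assume that $N\geqslant AR$. The
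  neighborhoods of radius $AR/10$ of the singular vertices are disjoint
  and do not depend on $N$. Every vertex outside them sees the same
  ball as a vertex of the triangular lattice or of a half-lattice.
  Among those vertices, the number that lie at a given distance
  $j\leqslant2R+1$ from the boundary is $BN$ minus a quantity
  independent of $N$. Finally, $T_N$ has $(FN^2+BN)/2$ vertices, plus
  its Euler characteristic. It follows that
  \[
    k_R(T_N)=\alpha_RFN^2+\beta_RBN+g_R(T)\qquad(N\geqslant AR),
  \]
  where $\alpha_R$ and $\beta_R$ do not depend on $T$.

  Let $R\leqslant R'\leqslant2R$ and $n=\lceil2AR\rceil$. By
  Lemma~\ref{lem:rsw}, $k_{R'}(T_N)-k_R(T_N)$ is bounded for
  $N\in\{n,2n,3n\}$. Take for $T$ a single face and interpolate in $N$.
  This gives $\alpha_{R'}-\alpha_R=O(R^{-2})$ and
  $\beta_{R'}-\beta_R=O(R^{-1})$. Going back to a general $T$, we then
  get $g_{R'}(T)-g_R(T)=O(1)$. In particular there are $\alpha$ and
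  $\beta$ such that $\alpha_R=\alpha+O(R^{-2})$ and
  $\beta_R=\beta+O(R^{-1})$.

  For $R=N/A$, Lemma~\ref{lem:rsw} gives $k(T_N)=k_R(T_N)+O(1)$. So
  $r_T(N)=g_{N/A}(T)+O(1)$, and the statement follows.
\end{proof}

\subsection{The logarithmic term}

\begin{proof}[Proof of Theorem~\ref{thm:CP}]
  Assume first that $T$ is a disk. The triangulation $T_m$ has $m^2F$
  faces, $mB$ boundary edges and the same singular vertices as $T$. So
  the family $T_1,T_2,T_4,T_8$ with coefficients $-8,14,-7,1$ is
  balanced. Since $(T_m)_N=T_{mN}$, Theorem~\ref{thm:det} and
  \eqref{eq:scale} give
  \[
    r_T(8N)-7r_T(4N)+14r_T(2N)-8r_T(N)\longrightarrow
    6\lambda h(T)\log2.
  \]
  In terms of $u(N):=r_T(2N)-r_T(N)-2\lambda h(T)\log2$, this reads
  \[
    u(4N)-6u(2N)+8u(N)\longrightarrow0.
  \]
  By Lemma~\ref{lem:poly}, $u$ is bounded. The number
  $\ell=\limsup|u(N)|$ satisfies $8\ell\leqslant7\ell$, so $u(N)\to0$.
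  Summing along the powers of $2$, and using Lemma~\ref{lem:poly} in
  between, we obtain $r_T(N)=2\lambda h(T)\log N+o(\log N)$. This is
  the result for disks.

  For a general $T$, insert the result for the disks $D^\sigma$ into
  \eqref{eq:stars}. It remains to check that the alternating sums of
  $F$, $B$ and $h$ over the stars are the corresponding quantities for
  $T$. For $F$ and $B$, we list in order the vertices, the interior
  edges, the boundary edges and the faces, and find
  \[
    3F-(3F-B)-B+F=F,\qquad (3F+2B)-2(3F-B)-3B+3F=B.
  \]
  For $h$, the centers of the wheels and fans contribute $h(T)$. All
  the other corners of the stars have angle $2\pi/3$ or $\pi/3$. Their
  signed numbers are respectively $(3F-B)-(3F-B)=0$ and
  $2B-(3F-B)-3B+3F=0$.
\end{proof}

\subsection{Contours}

\begin{proof}[Proof of Theorem~\ref{thm:contour}]
  Take for $T$ the whole triangular lattice, so that $\Gamma$ is a
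  subcomplex of $T$. By Lemma~\ref{lem:rsw}, the expected number of
  large clusters of $T_N$ meeting $\Gamma$ is $O(1)$. We count the
  small ones using \eqref{eq:ie}. The interior of $D^\sigma$ meets
  $\Gamma$ only if $\sigma$ is a vertex or an edge of $\Gamma$. For an
  edge, $\Gamma$ cuts the rhombus into two triangles. For a vertex, it
  cuts the hexagon into fans, one for each sector. Write $W$ for the
  hexagon, $Q$ for the rhombus and $Y^d$ for the fan with $d$ faces.
  The expected number of black clusters meeting $\Gamma$ is then
  \begin{equation}
    \sum_{v\in\Gamma}\Big(k(W_N)-\sum_{\text{sectors at }v}k(Y^d_N)\Big)
    -|\Gamma|\big(k(Q_N)-2k(Y^1_N)\big)+O(1),
    \label{eq:contour}
  \end{equation}
  where a sector has angle $d\pi/3$.

  One point in \eqref{eq:contour} needs an argument. In $Y^6$ the two
  sides of the slit carry independent colors, while in the plane they
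  carry the same ones. A connected set $K$ with $n$ outer neighbors is
  a black cluster with probability $2^{-|K|-n}$. So the two situations
  differ only for the sets that are adjacent to the same vertex $x$ of
  the slit from both sides. Suppose that such a set is a cluster, and
  let $r$ be the graph distance from $x$ to the tip. The cluster goes
  around the tip and contains no vertex of the slit. It therefore
  creates three arms in a half-plane, from $x$ to distance $r/2$. In
  either situation, the expected number of these clusters is at most
  $\sum_r r^{-2+o(1)}<\infty$, and the difference is absorbed in the
  $O(1)$.

  We now apply Theorem~\ref{thm:CP} to each term of \eqref{eq:contour}.
  The area terms cancel. Let $h_d=(9-d^2)/(72d)$. A vertex of degree
  $g$ in $\Gamma$ contributes $-2g$ to the perimeter, and
  $g(h_2-2h_1)-\sum h_d$ to $h$, where the sum is over its sectors. An
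  edge contributes $2$ to the perimeter and $-2(h_2-2h_1)$ to $h$. As
  the degrees add up to $2|\Gamma|$, the total perimeter is
  $-2|\Gamma|$, and the total value of $h$ is
  \[
    -\sum_{\text{sectors}}h_d
    =\frac1{24}\sum_\gamma\Big(\frac\gamma\pi-\frac\pi\gamma\Big).
  \]
  For a segment there are two sectors of angle $2\pi$, and this sum
  equals $1/8$.
\end{proof}

\section{Concluding remarks}
\label{sec:rem}

In a disk, all three statements about $k(T_N)$ remain valid if one also
counts the clusters that touch the boundary, with $\beta$ replaced by
$\beta+1/8$. Indeed, the number of such clusters, of both colors, is
one more than the number of interfaces ending on the boundary. The
expected number of black ones is thus exactly $BN/8+1/2$, and the
constant $1/2$ cancels in a balanced family by the Gauss--Bonnet
formula.

The value $c'(1)=2\lambda$ is obtained here without any reference to
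the random-cluster model. The factor $\sqrt3$ comes from the area of an
equilateral triangle, and the factor $5$ from that of a filled Brownian
loop. One can also compare \eqref{eq:nu} with the known density of the
interfaces winding around a point, which is $1/(2\pi\sqrt3)$ per unit
of $\log R$ \cite{SSW}. The clusters of both colors that enclose the
point are $3/2$ times as numerous, the excess being due to fjords.

\bigskip

Two refinements are not proved here. First, one expects the error term
in Theorem~\ref{thm:CP} to converge to a constant. Our argument would
give this along powers of $2$ if the convergence in \eqref{eq:big} had
a summable rate. Second, Theorem~\ref{thm:det} is restricted to disks,
where the filling of a cluster determines whether it is small. On a
torus, the non-contractible clusters contribute to the term of order
$1$ \cite{KZ}, and a different input is needed to compute it.

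\appendix

\section{Discrete and continuous fillings}

Filling is not a continuous operation, because a narrow fjord closes in
the limit. The following standard six-arm argument, in the spirit of
\cite{ADA}, shows that such a fjord is already closed on the lattice.
We take the lattice of mesh $\delta$ with a face $a$ centered at $0$,
and consider the clusters contained in a fixed disk.

\begin{lemma}
  \label{lem:fill}
  Couple the black clusters so that they converge almost surely. Let
  $\varepsilon>0$. With probability tending to $1$ as $\delta\to0$, for
  every limiting cluster $K$ of diameter at least $\varepsilon$, the
  corresponding cluster $K_\delta$ encloses $a$ if and only if
  $0\in\Fill(K)$.
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:rsw}, we may fix $\rho>0$ and assume that these
  finitely many clusters are at distance at least $3\rho$ from $0$. If
  $0\notin\Fill(K)$, some path from $0$ to infinity stays at positive
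  distance from $K$, so $K_\delta$ does not enclose $a$ for small
  $\delta$.

  Suppose now that $0\in\Fill(K)$, that $K_\delta$ is within Hausdorff
  distance $s\ll\rho$ of $K$, and that $K_\delta$ does not enclose $a$.
  Let $\pi$ be a simple dual path from $a$ to infinity, none of whose
  faces has a vertex in $K_\delta$. Some closed curve within distance
  $s$ of $K$ winds around $0$. So there is a closed polygon winding
  around $0$, with vertices in $K_\delta$ and sides of length at most
  $5s$. Replacing each side with a path in $K_\delta$ gives a closed
  path that avoids $\pi$, and hence does not wind around $0$. There are
  thus $x,y\in K_\delta$ with $|x-y|\leqslant5s$, and a path $\gamma$
  in $K_\delta$ between them, such that $\gamma\cup[y,x]$ winds around
  $0$.

  Let $D$ be the disk of center $x$ and radius $\rho$. If $x$ and $y$
  were connected in $D\setminus\pi$, we would get a closed curve
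  avoiding $\pi$ and winding around $0$. So a crosscut of $D$ contained
  in $\pi$ separates $x$ from $y$, and it meets $[x,y]$. The annulus
  $\{5s<|z-x|<\rho\}$ is then crossed twice by $\gamma$ and twice by
  $\pi$, in alternating order. In each of the four resulting sectors,
  no black path joins $\gamma$ to a face of $\pi$, so there is a white
  crossing.

  We have found six disjoint arms, two black and four white. The
  probability that this occurs around some point of the fixed disk is
  at most $s^{-2}s^{35/12+o(1)}$, which tends to $0$ with $s$.
\end{proof}

\end{document}
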